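\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\oB}{\mathbf 1_{\rm B}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf Stability of the Planar Front in Three Dimensions under Vlasov-Boltzmann and Vlasov-Fokker-Planck Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two species of particles in $\R^3$ repel each other through a Vlasov force and relax either by hard sphere collisions or by contact with a heat bath. Below the critical temperature both dynamics have a stationary planar front separating two phases. We prove that it is asymptotically stable under small three-dimensional perturbations, with no symmetry assumption and no restriction on the size of the force or on the Knudsen number. The perturbation decays like $t^{-1/2}$ for Boltzmann collisions and like $t^{-1/3}$ for the Fokker-Planck dynamics, and both rates are optimal in our class of data. Long waves on the interface are capillary waves in the first case and obey the linearized Mullins-Sekerka law in the second, with explicit coefficients.
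\end{abstract}

\noindent Keywords: {\it Vlasov-Boltzmann, Fokker-Planck, phase boundary, stability, capillary waves}

\section{Introduction and Notations.}

A flat boundary between two coexisting phases is the local model for every smooth interface. Bastea and Lebowitz \cite{BL} proposed a kinetic theory in which such a boundary is an exact equilibrium. The distributions $f_i(t,x,v)$, $i=1,2$, $(x,v)\in\R^3\times\R^3$, of two species solve
\begin{equation}\label{kin}
\partial_tf_i+v\cdot\nabla_xf_i+F_i\cdot\nabla_vf_i=C_i(f),\qquad F_i=-\nabla U*\rho_j,\quad \rho_j=\int f_j\,dv ,
\end{equation}
where $j=3-i$ throughout. The potential $U\in C_c^\infty(\R^3)$ is radial, nonnegative and nonincreasing in $|x|$, with $\beta=\int U>0$. We treat both the collision term of \cite{BL} and the heat bath of \cite{MM}:
\[
\text{(B)}\quad C_i(f)=\gamma\, Q(f_i,f_1+f_2),\qquad\qquad
\text{(FP)}\quad C_i(f)=\gamma\,\nabla_v\cdot(\nabla_vf_i+vf_i).
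\]
Here $\gamma>0$ is arbitrary and $Q$ is the hard sphere operator
\[
Q(f,g)=\int_{\R^3\times S^2}|(v-v_*)\cdot\omega|\,\big[f(v')g(v_*')-f(v)g(v_*)\big]\,dv_*d\omega,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Units are chosen so that the reference Maxwellian is $M=(2\pi)^{-3/2}e^{-|v|^2/2}$; the inverse temperature is then absorbed in $\beta$.

For both dynamics the free energy $\sum_i\int f_i(\ln f_i+|v|^2/2)+\int\rho_1\,U*\rho_2$ is formally nonincreasing, and $\rho_iM$ is stationary when $\ln\rho_i+U*\rho_j$ is constant. Fix a total density $n_\infty>2/\beta$. Then there are two pure phases $(\rho^+,\rho^-)$ and $(\rho^-,\rho^+)$, determined by
\begin{equation}\label{coex}
\rho^++\rho^-=n_\infty,\qquad \ln(\rho^+/\rho^-)=\beta[\rho],\qquad [\rho]:=\rho^+-\rho^->0 .
\end{equation}
We write $x=(y,z)\in\R^2\times\R$, and $v=(\bar v,v_z)$, $r=(\bar r,r_z)$ for other vectors. The front joining the phases is given by the following result of \cite{CCELM}, in the form stated in \cite[Theorem 1.1]{EGM1}.

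\begin{theorem}\label{front}
There is a smooth $w=(w_1(z),w_2(z))$ with $w_1$ increasing, $w_2(z)=w_1(-z)$ and $w_1(\pm\infty)=\rho^\pm$, such that $\ln w_i+U*w_j$ is constant. The limits are reached exponentially fast, and all derivatives of $w$ decay exponentially.
\end{theorem}

Differentiation gives
\begin{equation}\label{EL}
w_i'=-w_i\,U*w_j' .
\end{equation}
By (\ref{EL}) a zero of $w_i'$ would spread to the whole line, so $w_1'>0>w_2'$. We put $n=w_1+w_2$.

Esposito, Guo and Marra studied the stability of $wM$ under perturbations that depend only on $z$ and are invariant under the reflection exchanging the species. For (FP) they proved asymptotic stability \cite{EGM1}, and raised the same question for (B). In \cite{EGM2} they proved Liapunov stability for (B) in the symmetric one-dimensional class, leaving convergence open. The instability of the mixed phase is proved in \cite{EGM2,Z}. One-dimensional perturbations cannot bend the interface, so they do not see surface tension. The motion of a curved interface was derived by formal expansions in \cite{BELM} for (B) and in \cite{MM} for (FP). Multidimensional stability of planar fronts is known for several parabolic models: the Cahn-Hilliard equation \cite{KKT,Ho}, a nonlocal conservative equation in a cylinder \cite{CO}, and the Mullins-Sekerka flow \cite{OSW}. We know of no such result for a kinetic phase boundary.

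To state our results we need some notation. A hat denotes the Fourier transform in $y$, with dual variable $k$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and Hermitian product in all the variables present, summed over the species, and $\la v\ra=(1+|v|^2)^{1/2}$. Set
\[
\text{(B)}\quad p=2,\quad \|g\|_D^2=\|\la v\ra^{1/2}g\|^2;\qquad
\text{(FP)}\quad p=3,\quad \|g\|_D^2=\|\nabla_vg\|^2+\|\la v\ra g\|^2 .
\]
The dual norm is $\|\cdot\|_{D'}$; note that $\|\la v\ra g\|_{D'}\lesssim\|g\|_D$. Fix an integer $N\ge3$. The norm of $H^N(\R^3\times\R^3)$ is $\|\cdot\|_N$, and $H^N_D$ is the space with norm $\|g\|_{N,D}^2=\sum_{|\alpha|\le N}\|\partial_{x,v}^\alpha g\|_D^2$. Constants, including those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, depend only on $U,n_\infty,\gamma,N$. The symbol $\oB$ is $1$ in case (B) and $0$ in case (FP).

A {\it height} is a real function $\f(y)$ with $\nabla\f\in L^2$ whose Fourier transform is integrable and supported in the unit disc. We describe a solution by a height and a remainder:
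\begin{equation}\label{dec}
f_i(t,y,z+\f(t,y),v)=w_i(z)M+\sqrt{w_i(z)M}\,h_i(t,y,z,v).
\end{equation}
The initial datum is given in this form by a pair $(\f_0,h_0)$, of size
\[
\e=\|h_0\|_N+\sup_{|k|\le1}\Big(\|\hat h_0(k)\|+|k|\,|\hat\f_0(k)|\Big).
\]
With $\f_0=0$ this covers all perturbations that are small in $H^N\cap L^1_yL^2_{z,v}$. It also allows interfaces with tails $\f_0\sim|y|^{-1}$.

\begin{theorem}\label{main}
In each of the cases {\rm (B)} and {\rm (FP)} there are $\e_0,C>0$ with the following property. If $\e\le\e_0$, then (\ref{kin}) has a unique global solution such that
\[
M^{-1/2}\big(f-w(z-\f_0)M\big)\in C([0,\infty);H^N)\cap L^2_{\rm loc}([0,\infty);H^N_D).
\]
It is nonnegative if $f(0)$ is. It has the form (\ref{dec}), with $\f(0)=\f_0$ and
\begin{equation}\label{decay}
\|h(t)\|_N+\|\nabla\f(t)\|+\|\f(t)\|_{L^\infty}\le C\e\,(1+t)^{-1/p}.
\end{equation}
In particular the solution returns to the original front:
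\[
\sup_x\big\|M^{-1/2}(f(t,x,\cdot)-w(z)M)\big\|_{L^2_v}\le C\e\,(1+t)^{-1/p}.
\]
There are arbitrarily small data, with $f(0)\ge0$, for which the left side of (\ref{decay}) is at least $c\,\e\,t^{-1/p}$ for all large $t$.
\end{theorem}

The second theorem describes how the interface moves. The role of surface tension is played by
\begin{equation}\label{sigma}
\sigma=\int_{\R^3}\int_\R U(r)\,r_1^2\,w_1'(z)\,|w_2'(z-r_z)|\,dz\,dr>0 .
\end{equation}

\begin{theorem}\label{motion}
For the solution of Theorem \ref{main}, all $t\ge0$ and almost every $|k|\le1$, the following holds.
\begin{enumerate}
\item In case {\rm (B)},
\[
|k|\,\Big|\hat\f(t,k)-\hat\f_0(k)\cos\Omega t-\hat\f_1(k)\frac{\sin\Omega t}{\Omega}\Big|\le C\e\,|k|^{1/8}\big(1+|k|^{3/2}t\big),\qquad \Omega^2=\frac{\sigma|k|^3}{2n_\infty}.
\]
Here $\hat\f_1=\frac12\int\big(i\,{\rm sgn}(z)\,k,\ |k|\big)\cdot\hat u_0\,e^{-|k||z|}dz$, and $u_0=n^{-1}\sum_i\int v\sqrt{w_iM}\,h_{0,i}\,dv$.
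\item In case {\rm (FP)},
\[
|k|\,\big|\hat\f(t,k)-e^{-\kappa|k|^3t}\hat\f_0(k)\big|\le C\e\,|k|^{1/2},\qquad \kappa=\frac{\sigma n_\infty}{2\gamma[\rho]^2}.
\]
\end{enumerate}
\end{theorem}

The main terms on the left are in general of order $\e$. Part 1 is thus Kelvin's law for capillary waves between two fluids of density $n_\infty$, valid for any number of periods small compared to $|k|^{-1/8}$. Part 2 is the linearized Mullins-Sekerka law, uniformly in time.

There are three difficulties in the proof. The first is that a bent front is a local Maxwellian, so collisions do not act on it. The usual macroscopic estimates \cite{G2,Ka,DS} control the gradients of the chemical potentials, the velocity and the temperature. They give the damping rate $|k|^3$, which is too weak for the nonlinear terms of (B). We recover the pressure jump across the interface by testing the momentum balance with a divergence free field of thickness $1/|k|$. This gives the rate $|k|^2$.

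The second is the large force. As pointed out in \cite{EGM2}, the term $\nabla_xF\cdot\nabla_v$ can make Sobolev norms grow, and for this reason \cite{EGM2} and \cite{Ki} work in $L^\infty$. We use the fact that the force of the front on each species has a strict sign. A bounded function of $v_z$ then increases along trajectories, and it serves as a weight in the manner of Alinhac \cite{Al}. The compact part of the collision operator is handled by a multiplier form of the averaging lemma \cite{GLPS}, related to Kawashima's compensating functions \cite{Ka}.

The third is that the quadratic terms decay at best like $1/t$, which is not integrable. After flattening the interface, as is customary for planar viscous fronts \cite{HZ}, we show that they need only belong to $L^{4/3}\cap L^2$ in time for (B), and to $L^2$ for (FP).

Section 2 contains the spectral information. Section 3 treats the linearized equation at a fixed $k$. Section 4 gives the Sobolev estimate and proves global existence and decay. Section 5 proves Theorem \ref{motion} and the optimality of the rates.

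\section{Spectral Gaps of $L$ and $A_k$.}

We write $C_i(wM+\sqrt{wM}g)=\sqrt{w_iM}\,[-(Lg)_i+\Gamma_i(g)]$, with $L$ linear and $\Gamma$ quadratic. In case (FP), $L=\gamma(-\Delta_v+|v|^2/4-3/2)$ and $\Gamma=0$. In case (B), let $\Gamma_0(g,\tilde g)=M^{-1/2}Q(\sqrt Mg,\sqrt M\tilde g)$, let $\nu(v)$ be the collision frequency of $M$, and put $K_1g=\Gamma_0(g,\sqrt M)+\nu g$, $K_2g=\Gamma_0(\sqrt M,g)$. Then
\[
L=\gamma n\nu-K,\quad (Kg)_i=\gamma nK_1g_i+\gamma\sum_l\sqrt{w_iw_l}\,K_2g_l,\quad \Gamma_i(g)=\gamma\sum_l\sqrt{w_l}\,\Gamma_0(g_i,g_l).
\]
We use the following classical facts on hard spheres \cite{Gl,G1,G2}.
\begin{itemize}
\item $\nu\approx\la v\ra$, its derivatives are bounded, and $K_1,K_2$ are compact on $L^2_v$.
\item The operators $\nu-K_1-K_2$ and $\nu-K_1$ are symmetric. Their null spaces are spanned by $\{1,v,|v|^2\}\sqrt M$ and by $\sqrt M$ respectively, and they are coercive in the $D$ norm on the orthogonal complements.
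\item In the variable $v$,
\begin{equation}\label{bil}
\|\Gamma_0(g,\tilde g)\|_{D'}\lesssim\|g\|_D\|\tilde g\|+\|g\|\,\|\tilde g\|_D .
\end{equation}
The gain and loss terms obey (\ref{bil}) separately. Velocity derivatives of $\Gamma_0$ follow the Leibniz rule, with additional terms in which $\sqrt M$ is differentiated and which also obey (\ref{bil}).
\end{itemize}
Moreover, the iterated commutators of $\nabla_v$ with $K_1$ and $K_2$ are bounded on $L^2_v$. Indeed, Grad's kernels at $(v,v+r)$ are combinations of
\[
|r|^{-1}e^{-|r|^2/8-(2v\cdot r/|r|+|r|)^2/8}\qquad\text{and}\qquad |r|\,e^{-(|v|^2+|v+r|^2)/4},
\]
and their $v$ derivatives at fixed $r$ are bounded by integrable functions of $r$.

\begin{lm}\label{Lgap}
For each $z$ the operator $L$ is symmetric and bounded from $D$ to $D'$. Its null space consists of the pairs
\begin{equation}\label{null}
\sqrt{w_iM}\,\Big(\mu_i+u\cdot v+\theta\,\frac{|v|^2-3}2\Big),\qquad i=1,2,
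\end{equation}
with $u=0$, $\theta=0$ in case {\rm (FP)}. If $P$ is the orthogonal projection on it, then $\la Lg,g\ra\ge c\|(I-P)g\|_D^2$, uniformly in $z$.
\end{lm}

\noindent{\bf Proof.} In case (FP), $L$ is the harmonic oscillator. In case (B), make the orthogonal change of unknowns
\[
g_\parallel=n^{-1/2}(\sqrt{w_1}g_1+\sqrt{w_2}g_2),\qquad g_\perp=n^{-1/2}(\sqrt{w_2}g_1-\sqrt{w_1}g_2).
\]
Then $L$ acts as $\gamma n(\nu-K_1-K_2)$ on $g_\parallel$ and as $\gamma n(\nu-K_1)$ on $g_\perp$. \qed

\medskip
Let $U_k(z)=\int U(y,z)e^{-ik\cdot y}dy$, a real even function. At frequency $k$, the second variation of the free energy with respect to the densities is the bounded symmetric operator
\[
(A_ka)_i=\frac{a_i}{w_i}+U_k*a_j\qquad\text{on }L^2(\R)^2 .
\]
The next lemma extends the gap for $A_0$ proved in \cite{EGM1}, whose argument we follow.

\begin{lm}\label{Agap}
For $|k|\ge1$ we have $\la a,A_ka\ra\approx\|a\|^2$. For $|k|\le1$ and $a=\alpha w'+a^\perp$ with $\la a^\perp,w'\ra=0$,
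\begin{gather}
\la a,A_ka\ra\approx|k|^2|\alpha|^2+\|a^\perp\|^2,\label{gap}\\
|A_kw'|+|\partial_zA_kw'|\lesssim|k|^2e^{-c|z|},\qquad \la w',A_kw'\ra=\sigma|k|^2+O(|k|^4).\label{Aw}
\end{gather}
\end{lm}

\noindent{\bf Proof.} Using (\ref{EL}) to express $1/w_i$ and expanding the square, we get
\begin{equation}\label{gs}
\la a,A_ka\ra=\iint U(r)\,w_1'(z)|w_2'(z-r_z)|\,\Big|\frac{a_1}{w_1'}(z)-e^{-ik\cdot\bar r}\frac{a_2}{w_2'}(z-r_z)\Big|^2dz\,dr .
\end{equation}
Hence $A_k\ge0$, the kernel of $A_0$ is spanned by $w'$, and $A_k$ is injective for $k\ne0$.

The operator $\sqrt wA_k\sqrt w$ differs by a Hilbert-Schmidt operator from $a\mapsto (a_i+\sqrt{\rho^+\rho^-}\,U_k*a_j)_i$. The latter is at least $1-\beta\sqrt{\rho^+\rho^-}$. This number is positive, since by (\ref{coex}) $1/\beta$ is the logarithmic mean of $\rho^\pm$, which exceeds the geometric mean. By Weyl's theorem, $A_0$ is coercive on $\{w'\}^\perp$ and $A_k$ is coercive for $k\neq0$. Since $A_k$ is norm continuous in $k$ and tends to $1/w$ at infinity, the coercivity is uniform on $|k|\ge k_0$ for each $k_0>0$.

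Because $U$ is radial, $U_k-U_0$ and its $z$ derivative are $O(|k|^2)$, with support in a fixed interval. This gives the first part of (\ref{Aw}), and (\ref{gs}) with $a=w'$ gives the second. Finally, for small $k$,
\[
\la a,A_ka\ra=|\alpha|^2\la w',A_kw'\ra+\la a^\perp,A_0a^\perp\ra+O\big(|k|^2(|\alpha|+\|a^\perp\|)\|a^\perp\|\big),
\]
and (\ref{gap}) follows. \qed

\section{Estimates of the Hydrodynamic Part.}

In this section $k\ne0$ is fixed, functions depend on $(t,z,v)$, and $\nabla=(ik,\partial_z)$. The transport operator
\[
T_i=v\cdot\nabla+(\ln w_i)'\partial_{v_z}
\]
is skew-symmetric and commutes with multiplication by $\sqrt{w_iM}$. The linearized equation with a source is
\begin{equation}\label{lin}
\partial_tg+TY+LY=S,\qquad Y_i=g_i+\sqrt{w_iM}\,U_k*a_j,\qquad a_i=\int\sqrt{w_iM}\,g_i\,dv .
\end{equation}
We assume that $g$ and its first derivatives in $z,v$ have $D$ norm locally square integrable in time, and likewise for $\|S\|_{D'}$. The energy is
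\begin{equation}\label{en}
\cE=\la g,Y\ra=\la a,A_ka\ra+\big\|g-a\sqrt{M/w}\big\|^2 .
\end{equation}
The map $g\mapsto Y$ is symmetric, nonnegative and bounded uniformly in $k$. Therefore $\|Y\|^2\lesssim\cE$ and, with $m=(I-P)Y$,
\begin{equation}\label{enid}
\frac{d\cE}{dt}+2\la Lm,m\ra=2\Re\la S,Y\ra .
\end{equation}

Write $PY$ in the form (\ref{null}); then $\mu=A_ka$. The variables whose gradients are dissipated are
\[
Z=(\lambda_1,\lambda_2,u,\theta),\qquad \lambda_i=\mu_i+\theta\ln w_i .
\]
In case (FP), $Z$ reduces to $(\mu_1,\mu_2)$. We have $PY=\sum_lZ_le_l$, where the $e_l(z,v)$ are rapidly decreasing in $v$ and $\partial_ze_l$ decays exponentially in $z$. For $l=1,2$, the pair $e_l$ has $l$-th component $\sqrt{w_lM}$ and the other component zero. Let $\la\nabla\ra=(1+|k|^2-\partial_z^2)^{1/2}$, $\Lambda=|\nabla|\la\nabla\ra^{-1}$, and
\[
\cD=\|m\|_D^2+\|\Lambda Z\|^2,\qquad \Pi=\la\mu,w'\ra=\la a,A_kw'\ra .
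\]
The number $\Pi$ is the force that the interface exerts on the fluid.

For $|k|\le1$ we have $|k|\,\|Z\|\lesssim\|\Lambda Z\|$, and for any $q(z)$
\begin{equation}\label{loc}
\begin{gathered}
|\la Z_l,\partial_zq\ra|\lesssim\|q\|_{H^1}\|\Lambda Z\|,\\
|\la Z_l,q\ra|\lesssim\|q\|_{L^1\cap L^2}\|Z\|^{1/2}\|\Lambda Z\|^{1/2}\lesssim|k|^{-1/2}\|q\|_{L^1\cap L^2}\|\Lambda Z\| .
\end{gathered}
\end{equation}
For the second line, split $Z$ at $z$-frequency $1$ and apply $\|Z\|_{L^\infty}^2\lesssim\|Z\|\|\partial_zZ\|$ to the low frequencies.

We say that $S$ {\it has size at most} $\cN$ if $\|S\|_{D'}\le\cN$ and the moments $s_l=\int S\cdot e_l\,dv$ can be written as
\begin{equation}\label{size}
s_l=s_l^1+\partial_zs_l^2,\qquad \|s_l^1\|_{L^1\cap L^2}+\|s_l^2\|_{H^1}\le\cN,\qquad s_1^1=s_2^1=0 .
\end{equation}
For such a source and $|k|\le1$, (\ref{loc}) gives
\begin{equation}\label{SY}
|\la S,Y\ra|\lesssim\cN\big(\cD^{1/2}+\oB\,\cE^{1/4}\cD^{1/4}\big).
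\end{equation}

\begin{lm}\label{macro}
There is a quadratic functional $\cC_1$ with $|\cC_1|\lesssim\cE$ and
\[
\frac{d\cC_1}{dt}+c\|\Lambda Z\|^2\le C\big(\|m\|_D^2+\|S\|_{D'}^2\big).
\]
\end{lm}

\noindent{\bf Proof.} Put $\mathfrak m=\|m\|_D+\|S\|_{D'}$. Denote by $\mathcal R$ any function of $z$ with $\|\la\nabla\ra^{-1}\mathcal R\|\lesssim\mathfrak m$. This class is stable under multiplication by smooth functions of $w$ and under $A_k$. It contains the velocity moments of $Tm$, $Lm$ and $S$. A direct computation gives
\begin{align*}
\frac{T_i(PY)_i}{\sqrt{w_iM}}={}&\frac{\nabla\cdot(w_iu)}{w_i}+v\cdot\big(\nabla\lambda_i+(1-\ln w_i)\nabla\theta\big)+\frac{|v|^2-3}3\,\nabla\cdot u\\
&+\Big(v\otimes v-\frac{|v|^2}3I\Big):\nabla u+\frac{|v|^2-5}2\,v\cdot\nabla\theta .
\end{align*}
Let $J_i$ be the moment of $\sqrt{w_iM}\,m_i$ against $v$. Taking moments of (\ref{lin}),
\begin{gather}
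\partial_ta_i+\nabla\cdot(w_iu+J_i)=s_i,\label{mass}\\
\partial_t(u+J_i/w_i)+\nabla\lambda_i+(1-\ln w_i)\nabla\theta=\mathcal R .\label{mom}
\end{gather}
In case (B), let $\pi$ and $q$ be the moments of $\sqrt{M/w_1}\,m_1$ against $v\otimes v-|v|^2I/3$ and $v(|v|^2-5)/2$. Then $J_1+J_2=0$ and
\begin{equation}\label{13}
\partial_t\theta+\tfrac23\nabla\cdot u=\mathcal R,\quad
\partial_t\pi+\nabla u+\nabla u^T-\tfrac23(\nabla\cdot u)I=\mathcal R,\quad
\partial_tq+\tfrac52\nabla\theta=\mathcal R .
\end{equation}
The first of these is the average over the species with weights $w_i/n$.

Equation (\ref{mass}) contains the undifferentiated term $w_i'u_z$, which is not controlled by $\Lambda u$. However, by (\ref{EL}),
\[
\big(A_k(w'u_z)\big)_i=\int U(r)\,w_j'(z-r_z)\big[e^{-ik\cdot\bar r}u_z(z-r_z)-u_z(z)\big]dr ,
\]
and this has $L^2$ norm $O(\|\Lambda u\|)$. Since $\partial_t\mu=A_k\partial_ta$, we obtain
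\begin{equation}\label{dt}
\|\la\nabla\ra^{-1}\partial_t(\lambda,\theta)\|\lesssim\|\Lambda u\|+\mathfrak m,\qquad \|\la\nabla\ra^{-1}\partial_tu\|\lesssim\|\Lambda Z\|+\mathfrak m .
\end{equation}
The second bound is the average of (\ref{mom}) with weights $w_i/n$. Define
\[
\cC'=\Re\sum_i\la u+J_i/w_i,\la\nabla\ra^{-2}\nabla\lambda_i\ra,\qquad
\cC''=\Re\la\pi,\la\nabla\ra^{-2}\nabla u\ra+\Re\la q,\la\nabla\ra^{-2}\nabla\theta\ra .
\]
Both are $O(\|Y\|^2)$. By Plancherel,
\[
\la\nabla u+\nabla u^T-\tfrac23(\nabla\cdot u)I,\la\nabla\ra^{-2}\nabla u\ra\ge\|\Lambda u\|^2 .
\]
So (\ref{mom})--(\ref{dt}) give
\begin{align*}
\frac{d\cC'}{dt}&\le-\tfrac12\|\Lambda\lambda\|^2+C\big(\|\Lambda u\|^2+\|\Lambda\theta\|^2+\mathfrak m^2\big),\\
\frac{d\cC''}{dt}&\le-\|\Lambda u\|^2-\|\Lambda\theta\|^2+C\mathfrak m\big(\mathfrak m+\|\Lambda Z\|\big).
\end{align*}
Take $\cC_1=\cC'$ in case (FP), and $\cC_1=\cC''+\delta\,\cC'$ with $\delta$ small in case (B). \qed

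\medskip
We now estimate $\Pi$ in case (B). For $|k|\le1$ consider the divergence free field
\[
\xi^0=\Big(-i\,{\rm sgn}(z)\frac k{|k|},\,1\Big)e^{-|k||z|},
\]
and its convolution $\xi^\delta$ with a nonnegative mollifier in $z$ of width $\delta\in[1,1/|k|]$. Then $\nabla\cdot\xi^\delta=0$, $e^{-1}\le\xi_z^\delta(0)=1+O(|k|\delta)$, and
\begin{equation}\label{xi}
|\xi^\delta|\lesssim1,\quad|\partial_z\xi_z^\delta|\le|k|,\quad\|\xi^\delta\|\lesssim|k|^{-1/2},\quad\|\nabla\xi^\delta\|\lesssim\delta^{-1/2},\quad\|\xi^\delta-\xi^0\|\lesssim\delta^{1/2}.
\end{equation}

\begin{lm}\label{jump}
Assume {\rm (B)}, $|k|\le1$, and that $S$ has size at most $\cN$. For every $\xi\in H^1(\R)^3$ with $\nabla\cdot\xi=0$,
\begin{equation}\label{V1}
\frac d{dt}\la nu,\xi\ra=\la\mu,w'\xi_z\ra+O\big(\|m\|\,\|\nabla\xi\|+\cN(\|\xi\|_{L^\infty}+\|\nabla\xi\|)\big).
\end{equation}
In particular $V_\delta=\la nu,\xi^\delta\ra$ satisfies
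\begin{equation}\label{V2}
\frac{dV_\delta}{dt}=\xi^\delta_z(0)\,\Pi+O\big(\delta^{-1/2}\cD^{1/2}+\cN\big).
\end{equation}
Moreover, there is a quadratic functional $\cC_2$ with $|\cC_2|\lesssim\cE$ and $\frac{d}{dt}\cC_2+c|\Pi|^2\le C(\cD+\cN^2)$.
\end{lm}

\noindent{\bf Proof.} Let $e_i^\xi=\sqrt{w_iM}\,\xi\cdot v$. Then $Le^\xi=0$, $\la g,e^\xi\ra=\la nu,\xi\ra$, and
\[
T_ie_i^\xi=\sqrt{w_iM}\,\big((v\otimes v):\nabla\xi+(\ln w_i)'\xi_z\big).
\]
Since $\nabla\xi$ is traceless, the first term is orthogonal to the null space of $L$. Testing (\ref{lin}) with $e^\xi$ and using (\ref{size}) gives (\ref{V1}). By (\ref{loc}) and (\ref{xi}),
\[
|\la\mu,w'(\xi^\delta_z-\xi_z^\delta(0))\ra|\lesssim|k|^{1/2}\|\Lambda Z\|,
\]
and (\ref{V2}) follows.

Now take $\delta=1/|k|$ and $\cC_2=-\Re(\overline\Pi V_\delta)$. By (\ref{gap}) and (\ref{Aw}), $|\Pi|\lesssim|k|^2\|a\|\lesssim|k|\cE^{1/2}$. Also $|V_\delta|\lesssim|k|^{-1/2}\|u\|$, so $|\cC_2|\lesssim\cE$. By (\ref{mass}), (\ref{Aw}) and (\ref{loc}),
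\[
\Big|\frac{d\Pi}{dt}\Big|=\big|\la wu+J,\nabla A_kw'\ra+\la(s_1,s_2),A_kw'\ra\big|\lesssim|k|^{3/2}\cD^{1/2}+|k|^2\cN .
\]
Since $|V_\delta|\lesssim|k|^{-3/2}\cD^{1/2}$, the product $V_\delta\,d\Pi/dt$ is $O(\cD+\cN^2)$. Together with (\ref{V2}) this proves the last claim. \qed

\begin{theorem}\label{fiber}
There is a quadratic functional $\cF\approx\cE$, with constants independent of $k$, such that
\begin{equation}\label{high}
\frac{d\cF}{dt}+c\,\cF\le C\|S\|_{D'}^2\qquad\text{if }|k|>1,
\end{equation}
and, if $|k|\le1$ and $S$ has size at most $\cN$,
\begin{equation}\label{low}
\frac{d\cF}{dt}+c\,\cD+c|k|^p\cF\le C\cN^2+C\,\oB\,\cN^{4/3}\cF^{1/3}.
\end{equation}
\end{theorem}

\noindent{\bf Proof.} Let $|k|\le1$ and $\cF=\cE+\delta_1(\cC_1+\delta_2\oB\cC_2)$, with first $\delta_2$ and then $\delta_1$ small. By (\ref{enid}), (\ref{SY}) and Lemmas \ref{Lgap}, \ref{macro}, \ref{jump},
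\[
\frac{d\cF}{dt}+c\big(\cD+\oB|\Pi|^2\big)\le C\cN^2+C\cN\big(\cD^{1/2}+\oB\,\cE^{1/4}\cD^{1/4}\big).
\]
Young's inequality turns the right side into that of (\ref{low}), plus a small multiple of $\cD$. With $a=\alpha w'+a^\perp$, (\ref{gap}) gives
\[
\la a,A_ka\ra=\alpha\overline\Pi+\la a^\perp,\mu\ra\lesssim\la a,A_ka\ra^{1/2}\big(|k|^{-1}|\Pi|+\|\mu\|\big).
\]
Hence $\cE\lesssim\|Y\|^2+|k|^{-2}|\Pi|^2\lesssim|k|^{-2}(\cD+|\Pi|^2)$. This proves (\ref{low}) in case (B). In case (FP) we use $|\Pi|^2\lesssim|k|^{-1}\cD$, from (\ref{loc}).

For $|k|>1$ take $\cF=\cE+\delta_1\cC_1$, and use $\cE\lesssim\|Y\|_D^2\lesssim\cD$ and $|\la S,Y\ra|\le\|S\|_{D'}\|Y\|_D$. \qed

\section{Energy Estimates and Decay.}

We first control derivatives by the $L^2$ norm. This is done in the original coordinates, where no derivative is lost. Given a height $\f(t,\cdot)$, put
\[
W_i=w_i(z-\f),\qquad f_i=W_iM+\sqrt{W_iM}\,H_i,\qquad E=\|H\|+\|\nabla\f\| .
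\]
Thus $H(t,y,z+\f,v)=h(t,y,z,v)$ and $\|H\|=\|h\|$. By Bernstein's inequality all derivatives of $\nabla\f$ are $O(E)$ in $L^2\cap L^\infty$. So for $E\le1$ the norms $\|\cdot\|_N$ and $\|\cdot\|_{N,D}$ of $H$ are equivalent to those of $h$.

Let $\cT_i=\partial_t+v\cdot\nabla_x+F_i\cdot\nabla_v$, with the full force of (\ref{kin}). Then (\ref{kin}) reads
\begin{equation}\label{Heq}
\cT_iH_i+(LH)_i=-\Psi_i\sqrt{W_iM}-\tfrac12\Psi_iH_i+\Gamma_i(H),\qquad \Psi_i=\partial_t\ln W_i+v\cdot(\nabla\ln W_i-F_i),
\end{equation}
where $L$, $K$, $\Gamma$ and $n$ are evaluated at $z-\f$.

\begin{lm}\label{sob}
Suppose that $H\in C_tH^N\cap L^2_tH^N_D$ solves (\ref{Heq}) and that $\|\partial_t\f\|\lesssim E$. There are $\delta_0>0$ and a functional $I\approx\|H\|_N^2$ such that, as long as $\|H\|_N+E\le\delta_0$,
\[
\frac{dI}{dt}+c\|H\|_{N,D}^2\le CE^2 .
\]
\end{lm}

\noindent{\bf Proof.} The computations below are justified by the usual mollification. We have
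\[
\nabla\ln W_i-F_i=\nabla(\ln W_i+U*W_j)+\nabla U*(\rho_j-W_j).
\]
Up to a constant, $\ln W_i+U*W_j$ equals
\[
\int U(r)\big[w_j(z-r_z-\f(y-\bar r))-w_j(z-r_z-\f(y))\big]dr .
\]
Consequently $\partial_t\ln W_i$ and $\nabla\ln W_i-F_i$ are $O(E)$ in every $H^m(\R^3)$. In particular
\begin{equation}\label{force}
F_i=\big(0,0,(\ln w_i)'(z-\f)\big)+O(E)\qquad\text{in }C_b^{N}.
\end{equation}
Set $I_m=\|\nabla_{x,v}^mH\|^2$, $\mathcal J_m=\|\nabla^m_{x,v}H\|_D^2$, and
\[
\mathcal R_m=\sum_{l<m}\mathcal J_l+E^2+(\|H\|_N+E)\|H\|_{N,D}^2 .
\]
We claim that for $0\le m\le N$ there is a functional $\tilde I_m$ with
\begin{equation}\label{claim}
cI_m-CI_{m-1}\le\tilde I_m\le C(I_m+I_{m-1}),\qquad \frac{d\tilde I_m}{dt}+c\,\mathcal J_m\le C\mathcal R_m ,
\end{equation}
where $I_{-1}=0$. The lemma then follows with $I=\sum_m\vartheta^m\tilde I_m$, taking $\vartheta$ and then $\delta_0$ small.

By (\ref{bil}), $H^2(\R^3)\subset L^\infty$ and $\lfloor N/2\rfloor+2\le N$, the derivatives of order at most $N$ of the right side of (\ref{Heq}) have $D'$ norm $O\big(E+(\|H\|_N+E)\|H\|_{N,D}\big)$. Since $\la LH,H\ra\ge c\|H\|_D^2-CE^2$, (\ref{claim}) holds for $m=0$ with $\tilde I_0=I_0$. From now on $m\ge1$.

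\smallskip
{\it Step 1: the weight.} Let $G=(\nabla_x,\ell\nabla_v)^{\otimes m}H$, with $0<\ell\le1$. We have $[\ell\nabla_v,\cT_i]=\ell\nabla_x$ and $[\nabla_x,\cT_i]=\ell^{-1}\nabla F_i\cdot(\ell\nabla_v)$. All other commutators, including those with $L$, involve at most $m-1$ derivatives of $H$. Hence
\begin{equation}\label{Geq}
\cT_iG_i+(LG)_i=\mathcal B_i+\mathcal B_i',\qquad|\mathcal B_i|\le C_m\big(\ell+\ell^{-1}|\nabla F_i|\big)|G_i|,\qquad\|\mathcal B'\|_{D'}^2\le C_\ell\,\mathcal R_m ,
\end{equation}
with $C_m$ depending only on $m$.

In case (B), multiply (\ref{Geq}) by $\Theta_iG_i$, where
\[
\Theta_1=e^{-b_0\arctan v_z},\qquad\Theta_2=e^{b_0\arctan v_z}.
\]
Because $w_1'>0>w_2'$, (\ref{force}) gives
\[
-\frac{\cT_i\Theta_i}{\Theta_i}=\frac{b_0|(\ln w_i)'|}{1+v_z^2}+O(b_0E).
\]
We obtain
\[
\frac12\frac d{dt}\sum_i\int\Theta_i|G_i|^2+\sum_i\int\Theta_i\,d_i\,|G_i|^2\le\la KG+\mathcal B',\Theta G\ra,
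\]
where, with the functions of $w$ evaluated at $z-\f$,
\[
d_i=\gamma n\nu+\frac{b_0|(\ln w_i)'|}{2(1+v_z^2)}-C_m\ell-\frac{C_m}{\ell}|(\ln w_i)''|-C\big(b_0+\ell^{-1}\big)E .
\]
Choose $\ell$ so that $C_m\ell\le\gamma n\nu/4$. Since $w''$ decays and $\nu\approx\la v\ra$, we have $C_m\ell^{-1}|(\ln w_i)''|\le\gamma n\nu/4$ outside a compact set of $(z-\f,v)$. On that set $|(\ln w_i)'|/(1+v_z^2)$ is bounded below, so we can choose $b_0$ such that the second term of $d_i$ dominates the fourth. For $\delta_0$ small it follows that $d_i\ge\gamma n\nu/4$ everywhere.

By compactness, for any $\vartheta>0$ there is an orthogonal projection $P_0$ of finite rank on $L^2_v$, with range in $C_c^\infty$, such that $\|KG\|\le\vartheta\|G\|+C\|P_0G\|$. Fixing $\vartheta$ small, we conclude that
\begin{equation}\label{step1}
\frac d{dt}\sum_i\int\Theta_i|G_i|^2+c\,\mathcal J_m\le C\|P_0G\|^2+C\mathcal R_m .
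\end{equation}

In case (FP) take $\ell=1$ and $\Theta_i=1$. Then $\la LG-\mathcal B,G\ra\ge c\|G\|_D^2-C\|G\|^2$. Since $D$ is compactly embedded in $L^2_v$, we can choose $P_0$ with $\|G\|\le\vartheta\|G\|_D+\|P_0G\|$, and (\ref{step1}) holds again.

\smallskip
{\it Step 2: the velocity averages.} If a component of $G$ contains a $v$ derivative, integration by parts bounds its contribution to $\|P_0G\|^2$ by $CI_{m-1}$. It remains to bound $\|\int\psi\,G^\alpha dv\|^2$ for finitely many real $\psi\in C_c^\infty$ and $G^\alpha=\partial_x^\alpha H_i$, $|\alpha|=m$. By (\ref{Geq}), on a ball containing the support of $\psi$,
\[
(\partial_t+v\cdot\nabla_x)G^\alpha=\mathcal S,\qquad\|\mathcal S\|^2_{L^2_xH_v^{-2}}\lesssim\mathcal J_m+\mathcal R_m .
\]
Let $\tilde G(\eta,v)$ be the unitary Fourier transform of $G^\alpha$ in $x$. With $\tau=(v-v_*)\cdot\eta/|\eta|$ and $\delta>0$, define the real quantity
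\[
\mathfrak B=-\int_{|\eta|\ge1}\frac{d\eta}{|\eta|}\iint\frac{i\tau}{\tau^2+\delta^2}\,\psi(v)\psi(v_*)\,\tilde G(\eta,v)\overline{\tilde G(\eta,v_*)}\,dv\,dv_* .
\]
Then $|\mathfrak B|\le C_\delta I_m^{1/2}I_{m-1}^{1/2}$. In $d\mathfrak B/dt$ the transport term produces the kernel
\[
-\psi(v)\psi(v_*)\Big(1-\frac{\delta^2}{\tau^2+\delta^2}\Big).
\]
The Hilbert-Schmidt norm of $\psi(v)\psi(v_*)\delta^2/(\tau^2+\delta^2)$ is $O(\delta^{1/2})$. The kernel of $\mathfrak B$ is smooth in $v$ and $v_*$, and the frequencies $|\eta|\le1$ contribute $O(I_{m-1})$ to the average. Therefore
\[
\frac{d\mathfrak B}{dt}+\Big\|\int\psi\,G^\alpha dv\Big\|^2\le C\delta^{1/2}I_m+C_\delta I_{m-1}^{1/2}(\mathcal J_m+\mathcal R_m)^{1/2}.
\]
For $\delta$ small, the right side is at most an arbitrarily small multiple of $\mathcal J_m$ plus $C\mathcal R_m$. Adding multiples of the functionals $\mathfrak B$ to the one in (\ref{step1}) gives (\ref{claim}). \qed

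\begin{lm}\label{local}
There are $\delta_1,T_1>0$ such that, if $\f$ is a time independent height and $\|H(0)\|_N+\|\nabla\f\|\le\delta_1$, then (\ref{Heq}) has a unique solution in $C([0,T_1];H^N)\cap L^2(0,T_1;H^N_D)$. If $f(0)\ge0$, then $f\ge0$.
\end{lm}

\noindent{\bf Proof.} This is the standard iteration; see \cite{G1}. The iterate $f^{l+1}$ solves (\ref{kin}) with the force, the gain term and the collision frequency computed from $f^l$. The equation is linear and preserves positivity. Differentiate it as in (\ref{Geq}), with $\ell=1$ and no weight. Now bound $\mathcal B$ and $KG$ by the $H^N$ norms of the two iterates, and use Gronwall's inequality. For $\delta_1,T_1$ small, the iterates are $O(\delta_1)$ in $L^\infty_tH^N\cap L^2_tH_D^N$. By (\ref{bil}) and the bound $\|F(f)-F(\tilde f)\|_{L^2\cap L^\infty}\lesssim\|H-\tilde H\|$, they contract in the corresponding norm without derivatives. The same estimate gives uniqueness. \qed

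\medskip
We now choose the height. Let $\mathsf a_i$ and $\mathsf j_i$ be the moments of $\sqrt{w_iM}\,h_i$ against $1$ and $v$. Let $\la\cdot,\cdot\ra_z$ be the product in $z$, summed over the species, and let $\chi$ be the Fourier projection on $|k|\le1$. We require
\begin{equation}\label{ode}
\|w'\|^2\,\partial_t\f=\chi\Big(\nabla_y\cdot\la\bar{\mathsf j},w'\ra_z-\la\mathsf j_z,w''\ra_z-\la\mathsf a,w'\ra_z\Big),\qquad\f(0)=\f_0 .
\end{equation}
For a given solution $f$,
\[
\la\mathsf a,w'\ra_z=\sum_i\int\big(\rho_i(y,z)-w_i(z-\f)\big)\,w_i'(z-\f)\,dz,
\]
and the other two products have a similar form. They are globally Lipschitz functions of the value $\f(y)$, and they belong to $L^2_y$ for $\f=\f_0$. So (\ref{ode}) is a Lipschitz differential equation for $\f-\f_0$ in $\chi L^2$. It has a unique $C^1$ solution as long as $f$ exists, and $\|\partial_t\f\|\lesssim\|h\|$.

\begin{lm}\label{source}
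Let $\f$ solve (\ref{ode}) and suppose $E\le1$. Put
\[
g_i=h_i-\f\,w_i'\sqrt{M/w_i},\qquad b=\chi\la\mathsf a,w'\ra_z .
\]
Then $\hat g(k)$ solves (\ref{lin}) with a source $\hat S(k)$. With $\cN=C(E+\|h\|_N)(E+\|h\|_{N,D})$, the source $\hat S(k)$ has size at most $\cN$ for every $k$, and
\[
\int\|\hat S(k)\|_{D'}^2\,dk\le\cN^2,\qquad|\partial_t\hat b+\hat b|\lesssim\cN .
\]
\end{lm}

\noindent{\bf Proof.} Write $\dot\f=\partial_t\f+\bar v\cdot\nabla\f$ and $\Delta=\f(y)-\f(y-\bar r)$. The left side $\tilde f$ of (\ref{dec}) solves
\begin{gather*}
(\partial_t+v\cdot\nabla_x-\dot\f\,\partial_z+\tilde F_i\cdot\nabla_v)\tilde f_i=C_i(\tilde f),\\
\tilde F_i=-\int\nabla U(r)\,(w_j+\mathsf a_j)(y-\bar r,z-r_z+\Delta)\,dr .
\end{gather*}
The density of $g$ is $a=\mathsf a-\f w'$. Expanding in $\Delta$ and using (\ref{EL}),
\[
F_i^{(1)}:=\tilde F_i-(0,0,(\ln w_i)')=(0,0,\f(\ln w_i)'')-\nabla U*a_j+F_i^{(2)}+\partial_zF_i^{(3)},
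\]
where
\begin{align*}
F_i^{(2)}&=-\int\nabla U(r)\big[w_j(z-r_z+\Delta)-w_j(z-r_z)-\Delta\,w_j'(z-r_z)\big]dr,\\
F_i^{(3)}&=-\int\nabla U(r)\,\Delta\int_0^1\mathsf a_j(y-\bar r,z-r_z+\vartheta\Delta)\,d\vartheta\,dr .
\end{align*}
The function $\f w_i'M$ satisfies
\[
(\partial_t+T_i)(\f w_i'M)=\dot\f\,w_i'M+\f(\ln w_i)''v_zw_iM,
\]
and $L(h-g)=0$. Hence the terms linear in $\f$ combine to give (\ref{lin}), with
\begin{align}
S_i={}&\partial_z(\dot\f h_i)+\tfrac12(\ln w_i)'\dot\f h_i-F_i^{(1)}\cdot\Big(\nabla_v-\frac v2\Big)h_i\nonumber\\
&+\sqrt{w_iM}\,v\cdot\big(F_i^{(2)}+\partial_zF_i^{(3)}\big)+\Gamma_i(h).\label{S}
\end{align}

Let $U$ be supported in the ball of radius $R$, and define
\[
d(y)=|\partial_t\f(y)|+\sup_{|\bar r|\le R}|\nabla\f(y-\bar r)|+\int_{|\bar r|\le R}\|\mathsf a(y-\bar r,\cdot)\|_{L^2_z}\,d\bar r .
\]
Then $\|d\|_{L^2\cap L^\infty}\lesssim E$. Placing $z$ derivatives on $U$, we find for each $y$
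\[
\|F^{(1)}\|_{H^1_z}\lesssim d,\qquad|F^{(2)}|\lesssim d^2e^{-c|z|},\qquad\|F^{(3)}\|_{H^1_z}\lesssim d^2 .
\]
At fixed $y$, decompose the moments of (\ref{S}) as in (\ref{size}) by setting
\[
s_l^2=\sum_i\int\big(\dot\f h_i+\sqrt{w_iM}\,v\cdot F_i^{(3)}\big)(e_l)_i\,dv .
\]
The collision term has zero moments. Every remaining term in $s_l^1$ either carries an exponentially decaying factor in $z$, or is a product of $F^{(1)}$ and a moment of $h$. So it lies in $L^1_z\cap L^2_z$. For $l=1,2$ these terms sum to zero: the $\dot\f$ terms cancel because $\partial_ze_l=\frac12(\ln w_l)'e_l$, and the force terms conserve mass. Using also $H^1_z\subset L^\infty_z$ and (\ref{bil}), we see that $S(y)$ has size at most
\[
C\Big(d(y)+\|h(y)\|_{H^1_zL^2_v}\Big)\Big(d(y)+\|h(y)\|_D+\|\nabla_{z,v}h(y)\|_D\Big).
\]
The first factor is $O(E+\|h\|_N)$ in $L^2_y\cap L^\infty_y$, and the second is $O(E+\|h\|_{N,D})$ in $L^2_y$. The product is therefore $O(\cN)$ in $L^1_y\cap L^2_y$. The bounds on $\hat S$ follow from Minkowski's inequality and Plancherel's theorem.

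Finally, the mass equation reads $\partial_t\mathsf a_i-w_i'\partial_t\f+\nabla\cdot\mathsf j_i=s_i$. Together with (\ref{ode}) it gives $\partial_tb+b=\chi\la(s_1,s_2),w'\ra_z$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}} (existence and decay). Put $\tau=1+t$ and $\e_1=C_1\e$, with $C_1\ge1$ large and chosen below. Note that $E(0)\lesssim\e$. Let $[0,T)$ be the maximal interval on which the solution exists and
\begin{equation}\label{boot}
E(t)\le\e_1\tau^{-1/p},\qquad\|H(t)\|_N+E(t)\le\min(\delta_0,\delta_1,1).
\end{equation}
By Lemma \ref{local} and continuity, $T>0$. In what follows, time integrals are cut at $T$ and constants do not depend on $C_1$. Lemma \ref{sob} and Gronwall's inequality give
\begin{equation}\label{HN}
\|H(t)\|_N^2+\int_t^{t+1}\|H\|_{N,D}^2\lesssim\e_1^2\tau^{-2/p},\qquad\text{hence}\qquad\int_t^{t+1}\cN^2\lesssim\e_1^4\tau^{-4/p}.
\end{equation}
We will use the following elementary fact. If $\phi\ge0$ and $\int_t^{t+1}\phi\le\tau^{-\alpha}$ with $\alpha>1$, then for $0<\lambda\le1$
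\begin{equation}\label{conv}
\int_0^te^{-\lambda(t-t')}\phi(t')\,dt'\lesssim e^{-\lambda t/2}+\tau^{-\alpha}\min(\tau,\lambda^{-1}).
\end{equation}

For $|k|>1$ we have $\hat g=\hat h$. Integrating (\ref{high}) in $k$ and $t$ and using (\ref{HN}),
\begin{equation}\label{hi}
\int_{|k|>1}\|\hat h(t,k)\|^2dk\lesssim(\e^2+\e_1^4)\,\tau^{-4/p}.
\end{equation}

For $|k|\le1$ let $X=\cF(\hat g(k))+|\hat b(k)|^2$. Write $\hat{\mathsf a}=\alpha w'+a^\perp$. Then $\hat b=\alpha\|w'\|^2$ and $\hat a=(\alpha-\hat\f)w'+a^\perp$. So (\ref{gap}) and (\ref{en}) give
\[
X\approx\|\hat h(k)\|^2+|k|^2|\hat\f(k)|^2,\qquad X(0)\lesssim\e^2 .
\]
By (\ref{low}) and Lemma \ref{source}, with $\lambda=c|k|^p$,
\[
\frac{dX}{dt}+\lambda X\le C\cN^2+C\,\oB\,\cN^{4/3}X^{1/3}.
\]
Multiply by $e^{\lambda t}$, integrate, and absorb $\sup_{t'\le t}(e^{\lambda t'}X(t'))^{1/3}$ by Young's inequality. This yields
\[
X(t)\lesssim e^{-\lambda t}X(0)+\int_0^te^{-\lambda(t-t')}\cN^2dt'+\oB\Big(\int_0^te^{-\frac23\lambda(t-t')}\cN^{4/3}dt'\Big)^{3/2}.
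\]
We apply (\ref{conv}) to $\cN^2$ with $\alpha=4/p$. In case (B) we also apply it to $\cN^{4/3}$ with $\alpha=4/3$, which is allowed by (\ref{HN}) and H\"older's inequality. The result is
\[
X(t)\lesssim(\e^2+\e_1^4)\,e^{-c|k|^pt}+\e_1^4\begin{cases}\tau^{-2}\min(\tau,|k|^{-2})^{3/2}&\text{in case (B)},\\ \tau^{-4/3}\min(\tau,|k|^{-3})&\text{in case (FP)}.\end{cases}
\]
In both cases it follows that
\begin{equation}\label{point}
\|\hat h(t,k)\|^2+|k|^2|\hat\f(t,k)|^2\lesssim(\e^2+\e_1^4)\big(1+|k|\tau^{1/p}\big)^{-3},\qquad|k|\le1 .
\end{equation}

Integrating (\ref{point}) over $k\in\R^2$ and adding (\ref{hi}), we get $E(t)\le C_2(\e+\e_1^2)\tau^{-1/p}$. Choose $C_1\ge4C_2$, and then $\e_0$ so small that $\e_1^2\le\e$. Then $E(t)\le\frac12\e_1\tau^{-1/p}$. By (\ref{HN}), the second bound in (\ref{boot}) is also improved for $\e_0$ small. If $T$ were finite, Lemma \ref{local} with the height frozen at a time close to $T$ would continue the solution beyond $T$. The height would continue by (\ref{ode}), and (\ref{boot}) would persist by continuity. Hence $T=\infty$.

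Uniqueness and positivity follow from Lemma \ref{local}. Finally, (\ref{point}) gives
\[
\|\f(t)\|_{L^\infty}\lesssim\e\int_{\R^2}|k|^{-1}\big(1+|k|\tau^{1/p}\big)^{-3/2}dk\lesssim\e\,\tau^{-1/p}.
\]
With (\ref{HN}) this proves (\ref{decay}), and the uniform bound on $f-wM$ follows by Sobolev embedding. The lower bounds are proved at the end of Section 5. \qed

\section{Motion of the Interface.}

Fix $0<|k|\le1$ and apply the notation of Section 3 to $\hat g(k)$. From (\ref{low}), (\ref{HN}) and (\ref{point}),
\begin{equation}\label{known}
\|\hat h\|+|k||\hat\f|\lesssim\e,\qquad\int_0^\infty\cD\,dt\lesssim\e^2,\qquad\int_t^{t+1}\cN\lesssim\e\,(1+t)^{-2/p}.
\end{equation}
In case (B) we also have $\int_0^t\cN\lesssim\e\,t^{1/4}$, because $\cN$ is $O(\e)$ in $L^{4/3}(0,\infty)$. Since $a=\hat{\mathsf a}-\hat\f w'$, (\ref{Aw}) gives
\begin{equation}\label{Pi}
\Pi=-\sigma|k|^2\hat\f+O(\e|k|^2).
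\end{equation}
Let $\psi=e^{-|k||z|}$ in case (B) and $\psi=e^{-|k|\la z\ra}$ in case (FP), and put $\psi_1=\psi$, $\psi_2=-\psi$. Then $\|\psi\|\lesssim|k|^{-1/2}$, $\|\nabla\psi\|\lesssim|k|^{1/2}$, and $\sum_i\int w_i'\psi_i=2[\rho]+O(|k|)$. Therefore
\begin{equation}\label{Phi}
-\frac1{2[\rho]}\sum_i\la a_i,\psi_i\ra=\hat\f+O(\e|k|^{-1/2}).
\end{equation}

\noindent{\bf Proof of Theorem \ref{motion}, part 1.} Let $\Phi$ be the left side of (\ref{Phi}). By (\ref{mass}) and (\ref{size}),
\[
\frac{d\Phi}{dt}=-\frac1{2[\rho]}\la(w_1-w_2)u,\nabla\psi\ra+O\big(|k|^{1/2}(\cD^{1/2}+\cN)\big).
\]
The functions $w_1-w_2-[\rho]\,{\rm sgn}(z)$ and $n-n_\infty$ decay exponentially, and ${\rm sgn}(z)\nabla\psi=-|k|\xi^0$. Choose $\delta=|k|^{-3/4}$ and $V=V_\delta$. By (\ref{xi}),
\begin{equation}\label{Vu}
V=n_\infty\la u,\xi^0\ra+O(\e|k|^{-3/8}).
\end{equation}
Combining these facts with (\ref{V2}), (\ref{Pi}) and (\ref{Phi}), we get
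\begin{align*}
\frac{d\Phi}{dt}&=\frac{|k|}{2n_\infty}V+O\big(\e|k|^{5/8}+|k|^{1/2}(\cD^{1/2}+\cN)\big),\\
\frac{dV}{dt}&=-\sigma|k|^2\Phi+O\big(\e|k|^{5/4}+|k|^{3/8}\cD^{1/2}+\cN\big).
\end{align*}
Without the error terms, this is an oscillator of frequency $\Omega$ that conserves $\sigma|k|^2|\Phi|^2+|k||V|^2/(2n_\infty)$. Measure the errors in the equivalent norm $|k||\Phi|+|k|^{1/2}|V|$. By (\ref{known}), their integral over $[0,t]$ is at most
\[
C\e\big(|k|^{13/8}t+|k|^{7/8}t^{1/2}+|k|^{1/2}t^{1/4}\big)\lesssim\e|k|^{1/8}\big(1+|k|^{3/2}t\big).
\]
We have $\hat\f_1=\frac{|k|}2\la\hat u_0,\xi^0\ra$. So by (\ref{Phi}) and (\ref{Vu}), the initial value of $(\Phi,V)$ differs from $(\hat\f_0,2n_\infty\hat\f_1/|k|)$ by $O(\e|k|^{1/8})$ in the same norm. Duhamel's formula and (\ref{Phi}) conclude the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{motion}, part 2.} We test (\ref{lin}) with $e_i^\psi=\sqrt{w_iM}(\psi_i+\gamma^{-1}v\cdot\nabla\psi_i)$. Here
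\begin{gather*}
(Le^\psi)_i=\sqrt{w_iM}\,v\cdot\nabla\psi_i,\\
T_ie^\psi_i-(Le^\psi)_i=\gamma^{-1}\sqrt{w_iM}\big((v\otimes v):\nabla^2\psi_i+(\ln w_i)'\partial_z\psi_i\big).
\end{gather*}
Since $\|\nabla^2\psi\|\lesssim|k|$, we obtain
\[
\frac d{dt}\la\hat g,e^\psi\ra=\frac1\gamma\sum_i\la\mu_i,\nabla\cdot(w_i\nabla\psi_i)\ra+O\big(|k|\cD^{1/2}+|k|^{1/2}\cN\big).
\]
Let $q_i=(w_iz/\la z\ra)'$. Then $|q_i|\lesssim\la z\ra^{-3}$, $\int q_i=n_\infty$, and
\[
\nabla\cdot(w_i\nabla\psi)=-|k|q_i\psi-|k|^2w_i\la z\ra^{-2}\psi=-|k|q_i+O(|k|^2\la z\ra^{-2}).
\]
The functions $q_1-n_\infty w_1'/[\rho]$ and $q_2+n_\infty w_2'/[\rho]$ have mean zero and are derivatives of fixed $H^1$ functions. By (\ref{loc}) and $|k|\|\mu\|\lesssim\cD^{1/2}$,
\[
\sum_i\la\mu_i,\nabla\cdot(w_i\nabla\psi_i)\ra=-\frac{n_\infty|k|}{[\rho]}\,\Pi+O(|k|\cD^{1/2}).
\]
By (\ref{Phi}), the quantity $\Phi=-\la\hat g,e^\psi\ra/(2[\rho])$ equals $\hat\f+O(\e|k|^{-1/2})$. Using (\ref{Pi}) we arrive at
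\[
\frac{d\Phi}{dt}+\kappa|k|^3\Phi=O\big(\e|k|^{5/2}+|k|\cD^{1/2}+|k|^{1/2}\cN\big).
\]
Integrate against $e^{-\kappa|k|^3(t-t')}$. Each of the three errors contributes $O(\e|k|^{-1/2})$. For the second, use the Cauchy-Schwarz inequality and (\ref{known}). For the third, use (\ref{known}) and $\int_0^t e^{-\lambda(t-t')}(1+t')^{-2/3}dt'\lesssim\lambda^{-1/3}$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}} (optimality). Let $\epsilon>0$ be small. In case (FP) take $h_0=0$ and $\hat\f_0=\epsilon|k|^{-1}\mathbf 1_{|k|\le1}$. By Theorem \ref{motion}, $|k||\hat\f(t,k)|\gtrsim\epsilon$ for $|k|\le t^{-1/3}$ and $t$ large. Hence $\|\nabla\f(t)\|\gtrsim\epsilon\,t^{-1/3}$.

In case (B) we use a shear flow. Fix a real nonzero $\zeta\in C_c^\infty(\R)$ and put
\[
\xi(k,z)=\big(ik^\perp/|k|,\,0\big)\,|k|^{1/2}\zeta(|k|z).
\]
Let $u_*$ be the real vector field with $\hat u_*=\epsilon\,\xi\,\mathbf 1_{|k|\le1}$. Take $\f_0=0$ and $f_i(0)=w_iM(1+u_*\cdot v/\la v\ra)\ge0$. Then $\e\approx\epsilon$, and $\la nu,\xi\ra\gtrsim\epsilon$ at $t=0$. The field $\xi$ is divergence free, with $\xi_z=0$, $\|\xi\|\approx1$, $\|\xi\|_{L^\infty}\lesssim|k|^{1/2}$ and $\|\nabla\xi\|\lesssim|k|$. By (\ref{V1}) and (\ref{known}), $\la nu,\xi\ra$ changes on $[0,t]$ by at most $C\epsilon(|k|t^{1/2}+|k|^{1/2}t^{1/4})$. So $\|\hat h(t,k)\|\gtrsim\epsilon$ for $|k|\le ct^{-1/2}$, and $\|h(t)\|\gtrsim\epsilon\,t^{-1/2}$ for $t\ge1$. \qed

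\end{document}
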